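# Asymptotic density of collision orbits in the spatial three-body problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the spatial three-body problem with two masses of order $\mu$. We construct an open set of the phase space, independent of $\mu$, in which the collision orbits are $\mu^{1/26}$-dense, and an open subset in which the same holds for the escape orbits. For the planar problem we obtain density at the scale $\sqrt{\mu|\log\mu|}$, and we prove that the exponent $1/2$ is optimal in the circular restricted case.

## 1. Introduction

**A.** *Motivations.* The collision orbits of the three-body problem have measure zero [14]. A question which goes back to Siegel and Alekseev ([1], see [9]) asks whether they are nevertheless dense in some open set.

Guardia, Kaloshin and Zhang [9] gave an asymptotic answer for the planar circular restricted problem with small mass ratio $\mu$: in an open set independent of $\mu$, the collision orbits are $O(\mu^{1/20})$-dense. Their theorem leaves two problems. Does asymptotic density hold in space, and without the restriction to a massless body? What is the true exponent in the plane? We solve both.

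The spatial problem needs a different mechanism. In the plane, ellipses which cross form an open set, and a collision only requires the right phases. In space two generic ellipses are disjoint. One must wait a time of order $1/\mu$ for the secular motion to bring them together, and follow the solution through an unbounded number of close encounters on the way.

Let $P_0,P_1,P_2$ have masses $1,\mu m_1,\mu m_2$, where $m_1\ge0$, $m_2>0$ and $m_1+m_2=1$. The positions $x_1,x_2$ relative to $P_0$ satisfy
$$
\ddot x_j=-\frac{x_j}{|x_j|^3}+\mu\nabla_{x_j}R_j,\qquad
R_j=\frac{m_j}{|x_j|}+m_k\Big(\frac1{|x_j-x_k|}-\frac{x_j\cdot x_k}{|x_k|^3}\Big),\tag{1}
$$
with $\{j,k\}=\{1,2\}$. The case $m_1=0$ is the restricted problem. We put $y=x_2-x_1$, and call *collision orbit* a solution which reaches $y=0$ in finite positive time.

> **Remark.** All our results are asymptotic in $\mu$. The question of Siegel and Alekseev for a fixed value of $\mu$ remains open, and we do not claim that the exponent $1/26$ is optimal.

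**B.** *Statement of the main result.* Let $E$ denote the pair of oriented osculating ellipses, $n_j(E)$ their mean motions, and $\ell=(\ell_1,\ell_2)$ the mean anomalies, counted from origins depending smoothly on $E$. Equations (1) give $\dot E=\mu f(E,\ell)$. On the pairs of disjoint ellipses we define the *secular system*
$$
\frac{dE}{ds}=\bar F(E):=\frac{2\pi}{n_1}\,\frac1{4\pi^2}\int_{\mathbb T^2}f(E,\ell)\,d\ell .\tag{2}
$$
A pair $E_*$ is a *simple crossing* if the ellipses meet at exactly one point, with non-parallel tangents. Near $E_*$ the distance between the ellipses is $|D(E)|$, with $D$ smooth, and $v=dD(\bar F)$ extends continuously to $D=0$ (Section 3).

Let $\mathcal U$ be the set of states $(E,\ell)$ with disjoint ellipses whose secular solution ends, at a finite positive $s$, in a simple crossing with $v\ne0$. This set does not depend on $\mu$.

**Theorem 1.** *The set $\mathcal U$ is open and non-empty. For every compact $\mathcal K\subset\mathcal U$ and all sufficiently small $\mu>0$, each point of $\mathcal K$ is within distance $\mu^{1/26}$ of the initial condition of a collision orbit. If $m_1=0$, the same holds with the circular or elliptic motion of $P_2$ prescribed.*

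**Theorem 2.** *There is a non-empty open set $\mathcal U'\subset\mathcal U$, independent of $\mu$, on whose compact subsets the same conclusion holds for the orbits along which $P_1$ escapes hyperbolically.*

Theorem 2 is a local and asymptotic counterpart of Herman's question [10], whether the non-wandering set is nowhere dense.

**C.** *On the proof of Theorem 1.* Cardin and Guzzo [4] showed that a spatial close encounter is integrable, and we describe the encounters in similar terms. In the Kustaanheimo–Stiefel (KS) variables [11], the orbits through the collision are labelled by a parameter $\nu\in\mathbb S^3$, and the nearby orbits by Cartesian first integrals which are regular at the collision. The series of [4] are constructed for fixed $\mu$. We need uniformity in $\mu$, so we use the first integrals of the Keplerian part and estimate their drift. This allows us to launch an orbit from the collision with a prescribed velocity, and then to reverse time.

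We cannot control the phases of this orbit for a time $1/\mu$, so we estimate the later encounters in the worst case. Two facts make this possible. An encounter at distance $\Delta$ changes the ellipses by $O(\mu/\Delta)$, but it changes their distance only by $O(\mu|\log\mu|)$. Moreover, encounters can be frequent only inside resonances of low order, and the ratio of the mean motions cannot travel far enough to reach them.

**D.** *The optimal exponent in the plane.* Let $\mathcal U_2$ be the set of planar states with $y\ne0$ whose ellipses cross transversally at two points.

**Theorem 3.** *(i) For every compact $\mathcal K\subset\mathcal U_2$ there is $C$ such that, for small $\mu$, each point of $\mathcal K$ is within $C\sqrt{\mu|\log\mu|}$ of the initial condition of a collision orbit. This includes the restricted problem.*

*(ii) In the circular restricted problem, given $A>0$, every non-empty open subset of $\mathcal U_2$ contains, for small $\mu$, a ball of radius $A\sqrt\mu$ whose orbits have no collision.*

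**E.** *Earlier work on crossing orbits.* The secular system was continued through the crossings by Gronchi and Milani [7], and Gronchi and Tardioli [8] proved that the signed distance stays differentiable along it. Section 3 proves the versions of these facts that we need. Those papers concern the averaged equations, whereas we must compare them with true solutions.

Our division into resonant and non-resonant zones follows two-frequency averaging [2], and the estimate on blocks of revolutions is of Denjoy–Koksma type. An arithmetic choice of the period, to postpone the encounters, is also used in [9]. Invariant tori which accumulate on collisions were found, in hierarchical regimes, by Chenciner and Llibre [5], Féjoz [6] and Zhao [15]. Spatial orbits of second species were constructed by Bolotin and MacKay [3]. The mechanism behind Theorem 3(ii) is the resonant libration which protects Pluto from Neptune.

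The paper is organized as follows. Section 2 integrates the close encounters, Section 3 studies the secular system near a crossing, and Section 4 estimates blocks of revolutions. Theorems 1 and 2 are proved in Section 5, and Theorem 3 in Section 6. The Appendix recalls the small twist theorem.

All constants are uniform for small $\mu$ and for data in compact sets. We write $\|\cdot\|$ for the distance to $2\pi\mathbb Z$, and $\alpha=n_2/n_1$.

## 2. The close encounters

With $x_c=m_1x_1+m_2x_2$, equations (1) become
$$
\ddot y=-\mu\frac y{|y|^3}+\Gamma,\qquad \Gamma=\frac{x_1}{|x_1|^3}-\frac{x_2}{|x_2|^3}=O(|y|),\qquad \ddot x_c=-(1+\mu)\sum_jm_j\frac{x_j}{|x_j|^3}.
$$
The functions
$$
h=\frac{|\dot y|^2}2-\frac\mu{|y|},\qquad J=y\times\dot y,\qquad e=\frac{\dot y\times J}\mu-\frac y{|y|}
$$
satisfy
$$
\dot h=\dot y\cdot\Gamma,\qquad \dot J=y\times\Gamma,\qquad \mu\dot e=\Gamma\times J+\dot y\times(y\times\Gamma).\tag{3}
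$$

**The KS variables.** Let $A(u)$ be the KS matrix, $(y,0)=A(u)u=:(\pi(u),0)$, and $dt=|u|^2d\sigma$. The equations
$$
u''=\tfrac12hu+\tfrac12|u|^2A(u)^T(\Gamma,0),\qquad h'=2u'\cdot A(u)^T(\Gamma,0),
$$
together with those for $x_c$, are analytic at $u=0$. Their solutions which satisfy the bilinear relation and $2|u'|^2-h|u|^2=\mu$ project on solutions of (1) [11]. The data $u=0$, $u'=\sqrt{\mu/2}\,\nu$, $|\nu|=1$, give a solution through the collision. There $J=0$ and $e=-\pi(\nu)$, while $h,x_c,\dot x_c$ are arbitrary.

**Proposition 1.** *Let $x\ne0$, $V$ and $w^-\ne w^+$, with $|w^-|=|w^+|>0$, be given. There is a solution crossing the ball $|y|\le\mu^{1/2}$ such that, at the entrance $(-)$ and at the exit $(+)$,*
$$
x_j=x+O(\mu^{1/2}),\quad \dot x_1=V-m_2w^\pm+O(\mu^{1/2}),\quad \dot x_2=V+m_1w^\pm+O(\mu^{1/2}),
$$
$$
y\mp\mu^{1/2}\dot y/|\dot y|=O(\mu).\tag{4}
$$
*If $w^-=-w^+$, the solution passes through the collision.*

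**Proof of Proposition 1.** At $t=0$ take $x_c=x$, $\dot x_c=V$, and the pericentre of the Keplerian hyperbola of parameter $\mu$ with asymptotic velocities $w^\pm$. Then $J=O(\mu)$. For $w^-=-w^+$ we use the KS data with $\pi(\nu)=w^+/|w^+|$.

As long as $h$ is close to $|w^\pm|^2/2$, we have in the ball
$$
\frac{d^2}{dt^2}|y|^2=4h+\frac{2\mu}{|y|}+2y\cdot\Gamma\ge c>0,\qquad |y||\dot y|\le C\mu^{1/2}.\tag{5}
$$
So the ball is left in a time $O(\mu^{1/2})$ in both directions. By (3), $h$ changes by $O(\mu)$, while $J/\mu$ and $e$ change by $O(\mu^{1/2})$.

On the boundary $J=O(\mu)$, so the angle between $y$ and $\pm\dot y$ is $O(\mu^{1/2})$. This is (4). Put $\hat w=\dot y/|\dot y|$ and $\Omega=\sqrt{2h}\,J/\mu$. Then $e=\hat w\times\Omega\mp\hat w+O(\mu^{1/2})$ and $\hat w\cdot\Omega=0$, whence
$$
\hat w=\frac{\mp e+\Omega\times e}{1+|\Omega|^2}+O(\mu^{1/2}).
$$
At $t=0$ the fraction equals $w^\pm/|w^\pm|$. Finally, $|\dot y|=|w^\pm|+O(\mu^{1/2})$ and $\ddot x_c$ is bounded. $\square$

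The less deep encounters are perturbative.

**Lemma 1.** *Let $z^0(t)$ be a pair of Keplerian motions on a bounded time interval, away from $P_0$. Suppose $|y^0(t)|\ge c(\Delta+|t-t_c|)$, with $\mu^{2/3}\le\Delta\le C$. The solution $z$ of (1) with the same initial state satisfies*
$$
|z-z^0|\le C\frac\mu\Delta,\qquad |y-y^0|\le C\frac{\mu|\log\mu|}\Delta|y^0|,\qquad\int\frac{dt}{|y|^2}\le\frac C\Delta,\qquad \int\frac{dt}{|y|}\le C|\log\mu|.
$$

**Proof of Lemma 1.** While $|y|\ge|y^0|/2$, the difference $\xi$ of the positions satisfies $|\ddot\xi|\le C|\xi|+C\mu(\Delta+|t-t_c|)^{-2}$. Hence $|\dot\xi|\le C\mu/\Delta$ and
$$
|\xi(t)|\le C\mu\int^t\frac{(t-t')\,dt'}{(\Delta+|t'-t_c|)^2}\le C\mu\Big(\log\big(2+\tfrac1\Delta\big)+\frac{|t-t_c|}\Delta\Big)=o(|y^0|).
$$
So the assumption persists, and all the bounds follow. $\square$

## 3. The secular system near a crossing

Suppose the ellipses of $E_*$ meet at a point with non-parallel tangents. For $E$ near $E_*$, the map $\ell\mapsto y(E,\ell)$ locally parametrizes a smooth surface passing near $0$. Let $D(E)$ be its signed distance from $0$, and $N(E)$ its unit normal at the closest point. We choose the origins of the anomalies so that this point is $\ell=0$. Near a simple crossing we then have
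$$
|y|\asymp|D|+\|\ell_1\|+\|\ell_2\|.\tag{6}
$$
The function $f$ is linear in the perturbing forces. It is therefore a smooth function plus a smooth matrix applied to $y/|y|^3$, so that $|f|\le C|y|^{-2}$ and $|\nabla f|\le C|y|^{-3}$.

**Lemma 2.** *Near a simple crossing, $|dD(f)|\le C/|y|$.*

**Proof of Lemma 2.** The variation of $D$ is the $N$-component of the relative displacement of the ellipses at $\ell=0$. An impulse given to $P_j$ at the anomaly $\ell_j$ does not move $P_j$. So a unit impulse displaces its ellipse at $\ell_j=0$, normally to the tangent, by $O(\|\ell_j\|)$. This is $O(|y|)$ by (6), and the forces are $O(|y|^{-2})$. $\square$

By dominated convergence, $v=dD(\bar F)$ extends continuously to $D=0$.

**Lemma 3.** *Let $a(E,\ell)$ be smooth and supported near $\ell=0$. For $D\ne0$,*
$$
\int a\,\frac y{|y|^3}\,d\ell=\frac{2\pi\,\mathrm{sign}(D)\,a(E,0)}{|\partial_{\ell_1}y\times\partial_{\ell_2}y|(E,0)}\,N+I_0(E),
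$$
*where $I_0$ is continuous across $D=0$ and $|\nabla I_0|\le C(1+|\log|D||)$.*

**Proof of Lemma 3.** Write the surface as a graph $y=\zeta+(D+O(|\zeta|^2))N$ over a disc of radius $R$ in the plane orthogonal to $N$, with a frame smooth in $E$. The integral becomes $\int\tilde a(\zeta)\,y|y|^{-3}d\zeta$.

Subtract $\tilde a(0)\,y_0|y_0|^{-3}$, where $y_0=\zeta+DN$. Its integral is $2\pi\tilde a(0)\big(\mathrm{sign}\,D-D/\sqrt{R^2+D^2}\big)N$. The remainder is $O(|y_0|^{-1})$, and its derivatives with respect to $E$ are $O(|y_0|^{-2})$. Integration in $\zeta$ gives the claims. $\square$

Thus, near a simple crossing, $\bar F$ is continuous up to $D=0$ from each side, and
$$
|\bar F|\le C,\qquad|\nabla\bar F|\le C(1+|\log|D||).\tag{7}
$$
The Keplerian energy of $P_j$ has derivative $\mu n_j\partial R_j/\partial\ell_j$, which has zero average. Therefore
$$
d\alpha(\bar F)=0.\tag{8}
$$

**Proposition 2.** *The set $\mathcal U$ is open and non-empty.*

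**Proof of Proposition 2.** Let $E_*$ be a simple crossing with $v\ne0$. Since $\bar F$ is bounded and $v$ is continuous, every nearby pair with $Dv<0$ reaches a simple crossing close to $E_*$. This proves openness, and it remains to find one such $E_*$.

Take two coplanar ellipses with the same orientation, crossing transversally at points $X_1,X_2$ which are not aligned with $P_0$. The second ellipse may be prescribed. Rotate the first by a small angle $\iota\neq0$ around the line $P_0X_1$. We obtain a simple crossing at $X_1$.

Let $G_j>0$ be the angular momenta, and denote by $\perp$ the component normal to the original plane. For $\iota=0$, a unit normal impulse at $x_j$ displaces the ellipse normally at $X_1$ by $(x_j\wedge X_1)/G_j$. Tangential impulses produce no normal displacement. Hence
$$
dD(f)=-a\,\frac{y_\perp}{|y|^3}+\iota\Big(a'\cdot\frac y{|y|^3}+a''\Big),\qquad
a=m_1\frac{x_2\wedge X_1}{G_2}+m_2\frac{x_1\wedge X_1}{G_1}.
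$$
Here $a',a''$ are smooth, and $a,a'$ vanish at the crossing.

The bracket has a bounded average, by Lemma 3 near $X_2$ and by absolute integrability elsewhere. Away from $X_2$ the first term contributes $O(\iota)$, because $y_\perp=O(\iota\|\ell_1\|)$. Near $X_2$ the ellipses are disjoint, and we apply Lemma 3. The normal component of $I_0$ vanishes at $\iota=0$. So, as $\iota\to0^+$, $v$ tends to a non-zero multiple of
$$
(X_2\wedge X_1)\Big(\frac{m_1}{G_2}+\frac{m_2}{G_1}\Big)\ne0.\qquad\square
$$

## 4. Blocks of revolutions

Fix a secular arc $\bar E(s)$, $0\le s\le s_*$, which starts from a simple crossing $E_*$ with $v>0$ and has no other crossing. We extend it slightly beyond $s_*$ and work in a small neighbourhood of it. We use coordinates which include $\alpha$ and, near $E_*$, also $D$. Let $d(E)$ be the distance between the ellipses.

A *revolution* is the motion from $\ell_1=-\pi$ to $\ell_1=\pi$. At its beginning we define
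$$
\varphi=\ell_2+\pi\alpha,\qquad\Delta=d(E)+\|\varphi\|,\qquad F(E,\varphi)=\frac1{n_1}\int_{-\pi}^\pi f(E,\ell_1,\varphi+\alpha\ell_1)\,d\ell_1.
$$
By (6), $|y^0|\ge c(\Delta+|\ell_1|)$ along the Keplerian revolution. Hence $|F|\le C/\Delta$ and $|\nabla F|\le C/\Delta^2$, and near $E_*$ we have $|dD(F)|\le C(1+|\log\Delta|)$. The mean of $F$ over $\varphi$ is $\bar F$.

Let primes denote the values at the beginning of the next revolution. For $\Delta\ge\mu^{2/3}$, Lemmas 1 and 2 give
$$
E'=E+O(\mu/\Delta),\qquad\varphi'=\varphi+2\pi\alpha+O(\mu/\Delta),\qquad D'=D+O(\mu|\log\mu|),\tag{9}
$$
the last estimate being valid near $E_*$. For $\Delta\ge\mu^{1/3}$, the bounds on $\nabla f$ and $|z-z^0|$ also give
$$
E'=E+\mu F(E,\varphi)+O(\mu^2/\Delta^3).\tag{10}
$$
From now on $\varepsilon=\mu^{1/100}$, and an index $k$ refers to the $k$-th revolution.

**Lemma 4.** *Fix $c_1>0$. Consider $b\le\varepsilon^{-18}$ consecutive revolutions with $\Delta_k\ge c_1\varepsilon^{55}$, starting at $E$ and ending at $E^+$. Suppose that*
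$$
\max(\varepsilon^9,1/b)\le\rho\le\varepsilon^4,\qquad|\alpha(E)-a/b|\le C\rho/b,
$$
*with $a$ an integer prime to $b$.*

*(i) If $d=d(E)\ge c_1\varepsilon^{55}$, then $E^+=E+\mu b\,\bar F(E)+O(\mu b\,\rho\,|\log\mu|/d)$.*

*(ii) If $E$ is near $E_*$, then $D(E^+)=D(E)+\mu b\,\big(v(E)+O(\rho^{1/3}|\log\mu|)\big)$.*

**Proof of Lemma 4.** By (9), within the block $E_k=E+O(\varepsilon^{27})$, and the phases differ by $O(\varepsilon^9)$ from those of the rotation by $2\pi\alpha(E)$. So, up to errors $O(\rho)$, they occupy once each point of a grid of spacing $2\pi/b$. In particular,
$$
\#\{k:\|\varphi_k\|\le\tau\}\le Cb(\tau+\rho)\qquad(\tau\geq0).\tag{11}
$$

(i) The last estimate in (9) shows that $d(E_k)\asymp d$. If $d<\rho$, then (11) gives $\sum1/\Delta_k\le Cb(\rho/d+|\log\rho|)$. The claim follows from (9) and $|\bar F|\le C$.

If $d\ge\rho$, we use (10), whose remainder is $O(\mu^2\rho^{-3})=o(\mu\rho)$. We replace each $F(E_k,\varphi_k)$ by the mean of $F(E,\cdot)$ over the corresponding cell of the grid. The total error in $\sum F$ is at most
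$$
Cb\rho\int_{-\pi}^{\pi}\frac{d\varphi}{(d+|\varphi|)^2}\le C\frac{b\rho}d.
$$

(ii) Put $\tau=\rho^{1/3}$. By (9) and (11), the revolutions with $\|\varphi_k\|\le\tau$ contribute $O(\mu b\tau|\log\mu|)$. For the others we use (10), and replace $dD(F)$ by its mean over the cell, with error $O(\rho/\tau^2)=O(\tau)$. The integral of $dD(F)$ over the omitted cells is $O(\tau|\log\tau|)$. $\square$

## 5. The orbits issuing from a close encounter

Let $x$ be the crossing point of $E_*$. We write the two velocities there as $V_*-m_2w_*$ and $V_*+m_1w_*$.

**Proposition 3.** *There exist $V,w^+$ within $O(\varepsilon^4)$ of $V_*,w_*$ with the following property. For any angles $\ell^*$, the solution given by Proposition 1, with any $w^-$ bounded away from $w^+$, passes within $C\varepsilon^4\log^2\mu$ of $(\bar E(s_*),\ell^*)$. It has no collision between its exit from the ball and this passage.*

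**Proof of Proposition 3.** Choose a prime $q\in[\varepsilon^{-4},2\varepsilon^{-4}]$, and an integer $p$ not divisible by $q$ with $|p/q-\alpha(E_*)|\le2/q$. Put
$$
\delta=\varepsilon^{49}/8,\qquad k_0=\lfloor\varepsilon^{-45}\rfloor .
$$
By changing the speed of $P_1$ at $x$, we obtain a crossing $E_0=E_*+O(\varepsilon^4)$ with $\alpha(E_0)=p/q+\delta$. This defines $V$ and $w^+$.

By (4), the two Keplerian motions which osculate at the exit were within $O(\mu)$ of each other a time $\mu^{1/2}/|\dot y|$ earlier. So $D=O(\mu)$ at the exit, and Lemma 1 applies with $\Delta=\mu^{1/2}$ until $\ell_1=\pi$. Together with Lemma 2, it gives
$$
E_1=E_0+O(\mu^{1/2}),\qquad\varphi_1=2\pi\alpha(E_0)+O(\mu^{1/2}),\qquad D_1=O(\mu|\log\mu|).
$$

**The first $k_0$ revolutions.** Let $S_k=\mu^{1/2}+\mu\sum_{1\le i<k}1/\Delta_i$. By (9),
$$
E_k=E_0+O(S_k),\qquad\varphi_k=2\pi k\big(p/q+\delta+O(S_k)\big).
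$$
Note that $k_0\delta\le1/(4q)$. As long as $S_k/\delta$ is small and $k\le k_0$, we have $\|\varphi_k\|\ge k\delta$ if $q$ divides $k$, and $\|\varphi_k\|\ge1/q$ otherwise. Then
$$
S_{k+1}\le\mu^{1/2}+C\frac{\mu|\log\mu|}{q\delta}+\mu k_0q=O(\varepsilon^{50})=o(\delta).
$$
By induction these estimates hold up to $k_0$. In particular $\Delta_k\ge\varepsilon^{45}/8$ for $k\le k_0$.

We now continue for $k\le s_*/\mu+2q$, as long as
$$
|\alpha_k-p/q|\le q^{-2},\qquad|E_k-\bar E(\mu k)|\le\varepsilon^3.\tag{12}
$$
We shall improve both bounds.

**The distance between the ellipses.** Choose $s_1,v_0>0$ such that $v\ge v_0$ near the arc $\bar E([0,s_1])$. We apply Lemma 4(ii) to successive blocks with $b=q$ and $\rho=1/q$, starting from $k=1$. We bound the last incomplete block by (9). This gives
$$
D_k\ge v_0\mu k/2\qquad(k_0\le k\le s_1/\mu).
$$
The argument is inductive: the bound on $D_k$ uses only earlier revolutions, and it implies the hypothesis $\Delta_k\ge c_1\varepsilon^{55}$ for the $k$-th one. For $\mu k\ge s_1$, (12) keeps $d(E_k)$ bounded below. Thus
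$$
d(E_k)\ge c\mu k\quad(k\ge k_0),\qquad\sum_{k\ge k_0}\frac\mu{d(E_k)}\le C|\log\mu|.\tag{13}
$$

**The ratio of the mean motions.** Put $Q=\varepsilon^{-9}$ and $T=\varepsilon^{-18}$. Let $\mathcal G$ be the set of $\alpha$ such that $|j\alpha-i|>1/T$ for all integers $i$ and all $1\le j<Q$. In a bounded interval, its complement has measure $O(Q/T)=O(\varepsilon^9)$. By Dirichlet's theorem, each $\alpha\in\mathcal G$ has an irreducible fraction $a/b$ with $Q\le b\le T$ and $|b\alpha-a|\le1/T$.

We divide the revolutions $k\ge k_0$ into groups as follows.

- If $\alpha_k$ is within $\varepsilon^{27}$ of a point of $\mathcal G$, the next group is a block of length $b$, where $a/b$ is the fraction of that point. Lemma 4(i) applies with $\rho=\varepsilon^9$. By (8), $\alpha$ changes by $O(\mu b\varepsilon^9|\log\mu|/d(E_k))$.
- Otherwise the next group is a single revolution. It changes $\alpha$ by $O(\varepsilon^{45})$, so the segment $[\alpha_k,\alpha_{k+1}]$ misses $\mathcal G$.

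Let $\Psi$ be a primitive of the indicator function of $\mathcal G$. It is $1$-Lipschitz, and $\Psi(\alpha)$ is unchanged by the groups of the second kind. A last incomplete block contributes $O(\varepsilon^{27})$. By (13), $\Psi(\alpha_k)-\Psi(\alpha_{k_0})=O(\varepsilon^9\log^2\mu)$. Adding the measure of the complement of $\mathcal G$, we obtain
$$
|\alpha_k-p/q|\le C\varepsilon^9\log^2\mu=o(q^{-2}).\tag{14}
$$

**The other elements.** We apply Lemma 4(i) with $b=q$ and $\rho=1/q$. By (13), the errors add up to $O(\varepsilon^4\log^2\mu)$. At $k=k_0$ we have $E_k-\bar E(\mu k)=O(\varepsilon^4)$.

Near $E_*$, the segment joining $E_k$ to $\bar E(\mu k)$ lies in $\{D\ge c\mu k\}$. By (7), the Lipschitz constant of $\bar F$ on this segment is $O(1+|\log\mu k|)$, which is integrable in $s=\mu k$. The error of one Euler step for $\bar E$ is $O(\mu^2q^2|\log\mu|)$. The discrete Gronwall inequality gives
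$$
|E_k-\bar E(\mu k)|\le C\varepsilon^4\log^2\mu=o(\varepsilon^3).\tag{15}
$$

One revolution changes $E$ by $O(\varepsilon^{45})$. Hence (14) and (15) show that (12) never fails.

Finally, consider the $q$ revolutions which follow $k=\lfloor s_*/\mu\rfloor$. Their phases $\varphi_k$ are $O(1/q)$-dense in the circle, and $\ell_1$ takes every value in each of them. So the solution passes within $O(1/q)$ of $\ell^*$, with $E$ as in (15). $\square$

**Proof of Theorem 1.** Take a point of $\mathcal K$ and reverse the velocities. Since (1) and (2) are reversible, the new point lies at the end of a secular arc issuing from a simple crossing. We choose the sign of $D$ so that $v>0$, and apply Proposition 3 with $w^-=-w^+$.

Reversing the velocities again, we obtain a collision orbit which starts within $C\mu^{1/25}\log^2\mu<\mu^{1/26}$ of the given point. The constants are locally uniform in $\mathcal U$, hence uniform on $\mathcal K$.

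If $m_1=0$, then $x_c=x_2$, and Proposition 1 allows us to put $P_2$ exactly on its prescribed orbit. This changes the data by $O(\mu)$. A final time shift of size $O(\varepsilon^4)$ gives $P_2$ its prescribed phase. $\square$

**Proof of Theorem 2.** Let $\mathcal U'$ consist of the points of $\mathcal U$ whose crossing $(x,V,w)$ admits a vector $w'$, with $|w'|=|w|$, having the following property. The Keplerian motions issuing from $x$ with velocities $V-m_2w'$ and $V+m_1w'$ are a hyperbolic and an elliptic one, they are not rectilinear, and they do not collide again. This is an open condition.

To see that it can be satisfied, put $P_2$ on the unit circle, and $P_1$ on a coplanar parabola with the same orientation and pericentre distance $1/4$. Take for $x$ the outgoing intersection. Since $V$ is not parallel to $w$, a small rotation of $w$ increases $|V-m_2w|$ and gives a suitable $w'$. Now replace the parabola by a nearby ellipse, and tilt it as in Proposition 2. This shows that $\mathcal U'\neq\emptyset$.

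We repeat the proof of Theorem 1, taking for $w^-$ the vector $-w'$ rescaled to the length of $w^+$. The resulting orbit starts near the given point and leaves the ball with relative velocity close to $w'$. By Lemma 1, $P_1$ reaches any fixed large distance with radial velocity bounded below.

From then on, let $X$ be its position relative to the barycentre of $P_0,P_2$. While $x_2$ is bounded, $|\ddot X|\le C|X|^{-2}$, and the force exerted by $P_1$ on the relative motion of $P_0,P_2$ is $O(\mu|X|^{-3})$. So $|X|$ grows linearly, and $P_2$ stays close to its ellipse forever. $\square$

## 6. The planar problem

Near a point of $\mathcal U_2$ we choose two sections $\ell_1=\mathrm{const}$ which separate the two crossing points. A *passage* is the motion from one section to the next.

At the beginning of the $k$-th passage, we follow the Keplerian motion until $P_1$ reaches the crossing point. Let $\varphi_k\in\mathbb R$ be a lift of the anomaly of $P_2$ at that time, counted from the crossing point, and put $\Delta_k=\|\varphi_k\|$. For $\Delta_k\ge\mu^{2/3}$, Lemma 1 gives
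$$
E_{k+1}=E_k+O(\mu/\Delta_k),\qquad\varphi_{k+1}=\varphi_k+\beta_k(E_k)+O(\mu/\Delta_k).\tag{16}
$$
The smooth function $\beta_k$ depends only on the parity of $k$, and $\beta_0+\beta_1=2\pi\alpha$.

**Lemma 5.** *If, along a continuous arc of states at the beginning of a passage, $\varphi$ runs through $[-\mu^{1/2},\mu^{1/2}]$ modulo $2\pi$, then the arc contains a collision orbit.*

**Proof of Lemma 5.** Restrict to a subarc on which $|\varphi|\le\mu^{1/2}$, with opposite extreme values at the ends. Suppose that no collision occurs during the passage.

All these orbits enter a disc $|y|\le R$, with $R$ small and fixed. There $h$ is bounded below by a positive constant, by (3), and the first inequality in (5) holds. So each orbit has a unique closest approach, which depends continuously on the orbit. At that moment $y$ and $\dot y$ are orthogonal and non-zero. Hence $y\wedge\dot y$ has a constant sign along the subarc.

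At the two ends Lemma 1 applies, and gives $y\wedge\dot y=(\varphi/n_2)(\dot x_1\wedge\dot x_2)(1+o(1))$. These values have opposite signs, a contradiction. $\square$

**Proof of Theorem 3(i).** It suffices to consider sequences $\mu\to0$, $r\to0$ with $r^2/(\mu|\log\mu|)\to\infty$, and to find a collision orbit within $O(r)$ of any point of $\mathcal K$ along a subsequence.

In one of the two directions of time, the point reaches a section with $|y|$ bounded below. We may therefore assume that it lies on a section. Let $\alpha^*$ be its value of $\alpha$.

**The arc of initial conditions.** Dirichlet's theorem gives an irreducible $p/q$ with $q\le r^{-1/2}$ and $|q\alpha^*-p|\le r^{1/2}$. Let $\hat\alpha$ be obtained by moving $\alpha^*$ a distance $r$ away from $p/q$. We assume $\hat\alpha>p/q$, the other case being symmetric. Then $\omega=q\hat\alpha-p$ satisfies
$$
qr\le\omega\le2r^{1/2},\qquad q\omega\le2.
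$$
We shall fix a small constant $\kappa$, and then a large constant $A$.

Take an arc of initial states parametrized by $\lambda=\alpha\in\Lambda=[\hat\alpha-\kappa r,\hat\alpha+\kappa r]$, leaving the orbit of $P_2$ unchanged. Let $\varphi^0_k(\lambda)$ be the phases of the Keplerian motions. By choosing $\partial_\lambda\varphi_0$ equal to a large constant, we ensure that $\partial_\l\varphi_k^0\asymp k+1$ for all $k\geq0$, where $\partial_\l=\partial_\lambda$. The arc lies within $O(r)$ of the given point.

**An a priori estimate.** Put $S_k=\mu\sum_{i<k}1/\Delta_i$. While $S_k/r$ is small, (16) gives
$$
\varphi_{i+2m}-\varphi_i=2\pi m\big(\lambda+O(S_k)\big)\qquad(i+2m\le k).
$$
By distinguishing whether $q$ divides $m$, we obtain the *separation property*
$$
\|\varphi_{i+2m}-\varphi_i\|\ge\omega\qquad\text{for }1\le m\le\frac1{4\omega}.\tag{17}
$$
It also holds for the phases $\varphi^0$.

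Fix $M,c>0$, and suppose $\Delta_i\ge cr$ for all $i<k\le M/\omega$. Summing over a bounded number of stretches of length $1/(4\omega)$ gives $S_k\le C\mu(1/r+|\log\mu|/\omega)=o(r)$. By induction the smallness of $S_k/r$ persists, and
$$
E_k=E_0+o(r),\qquad\varphi_k=\varphi_k^0+o((k+1)r).\tag{18}
$$

**The early passages.** Put $k_1=\lceil A\omega/r\rceil$, so that $Aq\le k_1\le CA/\omega$. Call a pair $(k,\lambda)$ *critical* if $k\le k_1$, $\lambda\in\Lambda$ and $\varphi_k^0(\lambda)\in2\pi\mathbb Z$.

For each $k$ there is at most one such $\lambda$, and its existence forces $\|\varphi^0_k(\hat\alpha)\|\le CA\omega$. By (17), the number of critical pairs is bounded. Along a subsequence, the numbers $(\lambda-\hat\alpha)/r$ of these pairs converge.

Suppose that one of the limits lies in $(-\kappa,\kappa)$. Among the pairs with this limit, let $(k,\hat\lambda)$ have the least $k$. For a small fixed $c'>0$ we then have
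$$
\|\varphi_i^0(\lambda)\|\ge cc'(i+1)r\qquad\text{for }|\lambda-\hat\lambda|\le c'r,\ i<k.
$$
By induction, (18) holds on this interval up to $k$. So $\varphi_k$ crosses $2\pi\mathbb Z$ with a margin of order $r$, and Lemma 5 gives a collision orbit.

Otherwise, on $\Lambda'=\{|\lambda-\hat\alpha|\le\kappa r/2\}$ the same induction gives $\Delta_i\ge c\kappa(i+1)r$ for $i\le k_1$, with $c$ independent of $\kappa$ and $A$. We choose $A$ so large that two conditions hold:

- $\Delta_i\ge400\omega$ on $\Lambda'$ for $k_1/2\le i\le k_1$;
- the interval $\varphi_k(\Lambda')$ has length at least $30\omega$ whenever $k\ge k_1$ and (18) holds.

The phases of $q$ consecutive even passages are within $7\omega$ of a grid of spacing $2\pi/q$. So the first condition implies $q\omega\le1/100$.

**The approach to the collision.** While (18) holds, every $2q$ passages increase the phase, modulo $2\pi$, by an amount between $6\omega$ and $7\omega$. In view of the grid just described, there is a first $K>k_1$ such that $\Delta_K\le10\omega$ somewhere on $\Lambda'$, and $K\le k_1+C/\omega$.

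The connected set $\varphi_{K-2q}(\Lambda')$ stays at a distance greater than $10\omega$ from $2\pi\mathbb Z$. Hence, for a suitable lift, the maximum of $\varphi_K$ on $\Lambda'$ lies in $[-10\omega,-3\omega]$. Therefore $\varphi_K$ takes every value in $[-25\omega,-10\omega]$.

For $K\le k\le K+6q$, put $t_k=\varphi^0_K(\hat\alpha)-\varphi^0_k(\hat\alpha)$, considered modulo $2\pi$. As long as the preceding passages have $\Delta_i\ge\omega/10$, (16) and (18) give
$$
\varphi_k(\lambda)=\varphi_K(\lambda)-t_k+O(\kappa\omega)+o(\omega).
$$
The constant in $O(\kappa\omega)$ depends only on $\mathcal K$. We fix $\kappa$ so that the error is less than $\omega/100$.

By (17), the $t_k$ of equal parity are $\omega$-separated. Take $k=K+6q$, for which $t_k=-6\pi\omega$. If some earlier $t_{k'}$ is within $\omega/4$ of it, replace $k$ by $k'$. In either case $t_k$ is at a distance greater than $\omega/4$ from all the earlier values.

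Choose a subarc on which $\varphi_K$ runs through $[t_k-\omega/8,\,t_k+\omega/8]$ without leaving it. On this subarc the passages $K\le i<k$ have $\Delta_i\ge\omega/10$, and $\varphi_k$ runs through $[-\omega/10,\omega/10]$. Lemma 5 concludes the proof. $\square$

**Proof of Theorem 3(ii).** Let $P_2$ move on the unit circle. In the rotating frame and in the Delaunay variables $(L,G,\ell,g)$ of $P_1$, the Hamiltonian is
$$
H=-\frac1{2L^2}-\sqrt{1+\mu}\,G-\mu R,\qquad R=\frac1{|y|}-x_1\cdot x_2.
$$
In the given open set choose a point whose Keplerian motion is resonant, $L^3=p/q$, and has no collision. Let $W(g)$ be the integral of $R$ over $q$ revolutions of the resonant Keplerian orbit, as a function of its phase $g$ on a fixed section $\ell=\mathrm{const}$.

The phase of our point lies between two consecutive collision values $g_-<g_+$. The function $W$ is analytic on $(g_-,g_+)$. Since the crossings are transversal, $W'(g)\sim-c_\pm/(g-g_\pm)$ at the two ends, with $c_\pm>0$. In particular $W\to+\infty$ there.

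Consider the levels of $H$ within $O(\sqrt\mu)$ of that of our point. On each of them put $I=(G-G_0)/\sqrt\mu$, where $G_0$ is the resonant value. The $q$-th return map preserves area. On compact subsets of $(g_-,g_+)\times\mathbb R$ it has the form
$$
g\mapsto g-a\sqrt\mu\,I+O(\mu),\qquad I\mapsto I+\sqrt\mu\,W'(g)+O(\mu),
$$
with $a>0$, uniformly with all derivatives. Up to $O(\mu)$, this is the time-$\sqrt\mu$ map of a Hamiltonian flow with energy $\mathcal E=aI^2/2+W(g)$.

For large $\mathcal E$ the level curves are regular and closed, and enclose an area $O(\sqrt{\mathcal E})$. The period is the derivative of this area, so it is not constant on any half-line. Thus there are arbitrarily high levels with non-zero twist.

The ball of radius $A\sqrt\mu$ around our point meets the section in $|I|\le CA$, with $g$ close to its central value. Choose a level with non-zero twist which surrounds this set. In action-angle variables, the theorem of the Appendix gives an invariant curve close to that level. Its interior is invariant and consists of orbits which stay away from both primaries. $\square$

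## Appendix: the small twist theorem

We use the following theorem of Moser [12], see also [13]. Let $\Omega(I)$ be smooth on a compact interval, with $\Omega'\ne0$. Consider smooth maps, defined on an annulus, of the form
$$
(\theta,I)\mapsto\big(\theta+\gamma\,\Omega(I)+\gamma\,o(1),\ I+\gamma\,o(1)\big),
$$
where $o(1)\to0$ in every $C^k$ norm as $\gamma\to0$. Suppose that every closed curve which is close to a circle $I=\mathrm{const}$ meets its image. Then, for small $\gamma>0$, there is an invariant closed curve surrounding the annulus.

In Section 6 we have $\gamma=\sqrt\mu$, and the intersection property follows from the preservation of area in the enclosed disc.

## References

[1] V. M. Alekseev, Final motions in the three-body problem and symbolic dynamics, *Russian Math. Surveys* 36:4 (1981), 181–200.

[2] V. I. Arnold, V. V. Kozlov, A. I. Neishtadt, *Mathematical Aspects of Classical and Celestial Mechanics*, 3rd ed., Springer, 2006.

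[3] S. Bolotin, R. S. MacKay, Nonplanar second species periodic and chaotic trajectories for the circular restricted three-body problem, *Celestial Mech. Dynam. Astronom.* 94 (2006), 433–449.

[4] F. Cardin, M. Guzzo, Integrability of close encounters in the spatial restricted three-body problem, *Commun. Contemp. Math.*, DOI 10.1142/S0219199721500401.

[5] A. Chenciner, J. Llibre, A note on the existence of invariant punctured tori in the planar circular restricted three-body problem, *Ergodic Theory Dynam. Systems* 8\* (1988), 63–72.

[6] J. Féjoz, Averaging the planar three-body problem in the neighborhood of double inner collisions, *J. Differential Equations* 175 (2001), 175–187.

[7] G. F. Gronchi, A. Milani, Averaging on Earth-crossing orbits, *Celestial Mech. Dynam. Astronom.* 71 (1998), 109–136.

[8] G. F. Gronchi, C. Tardioli, The evolution of the orbit distance in the double averaged restricted 3-body problem with crossing singularities, *Discrete Contin. Dyn. Syst. B* 18 (2013), 1323–1344.

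[9] M. Guardia, V. Kaloshin, J. Zhang, Asymptotic density of collision orbits in the restricted circular planar 3 body problem, *Arch. Ration. Mech. Anal.* 233 (2019), 799–836.

[10] M. Herman, Some open problems in dynamical systems, *Proceedings of the ICM, Berlin 1998*, Vol. II, 797–808.

[11] P. Kustaanheimo, E. Stiefel, Perturbation theory of Kepler motion based on spinor regularization, *J. Reine Angew. Math.* 218 (1965), 204–219.

[12] J. Moser, On invariant curves of area-preserving mappings of an annulus, *Nachr. Akad. Wiss. Göttingen Math.-Phys. Kl. II* (1962), 1–20.

[13] C. L. Siegel, J. Moser, *Lectures on Celestial Mechanics*, Springer, 1971.

[14] D. G. Saari, Improbability of collisions in Newtonian gravitational systems, *Trans. Amer. Math. Soc.* 162 (1971), 267–271.

[15] L. Zhao, Quasi-periodic almost-collision orbits in the spatial three-body problem, *Comm. Pure Appl. Math.* 68 (2015), 2144–2176.
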